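\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{Vol}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}

\title{Entropy and volume growth below H\"older regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a $C^{1+\alpha}$ diffeomorphism, the entropy of an ergodic measure is at most a volume growth rate plus the remaining positive Lyapunov exponents. We find the exact regularity that this bound requires. It holds when the derivative has a modulus of continuity $\omega$ with $\int_1^\infty|\log\omega(e^{-s})|s^{-2}\,ds=\infty$. For every other modulus it fails in every dimension at least four. In particular, the inequalities of Przytycki and Newhouse are false for $C^1$ diffeomorphisms. On surfaces, we prove them for all $C^1$ diffeomorphisms.
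\end{abstract}

\section{Introduction}

The entropy of a differentiable map can be estimated by how much the map stretches. Ruelle \cite{Rue} bounded the entropy of an ergodic measure of a $C^1$ map by the sum of its positive Lyapunov exponents. In class $C^{1+\alpha}$, Przytycki \cite{Prz} bounded the topological entropy by the growth of $\int\|\wedge Df^n\|$, and Newhouse \cite{New} bounded it by the volume growth of smooth disks. Cogswell \cite{Cog} showed in class $C^2$ that local unstable manifolds can serve as the disks.

Zang \cite{Zan} combined the two kinds of bound. For a $C^2$ diffeomorphism, the entropy is at most the volume growth of a strong unstable manifold plus the positive exponents transverse to it. Brown's extension \cite{Bro} of the Ledrappier--Young formula \cite{LY} carries this to $C^{1+\alpha}$. Below H\"older regularity, unstable manifolds may not exist \cite{Pug,BCS}, so one asks for the bound with disks:
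\begin{equation}\label{main}
h(f,\mu)\le v_k(f)+\sum_{j>k}\max(\chi_j,0).
\end{equation}
Here $v_k(f)$ is the volume growth of $k$-dimensional disks, and $\chi_1\ge\chi_2\ge\cdots$ are the exponents of $\mu$. The $C^1$ results of this kind known to us all assume a dominated splitting: see Saghin \cite{Sag}, Guo--Liao--Sun--Yang \cite{GLSY} and Yang--Zang \cite{YZ}. So does Tong's $C^1$ Ledrappier--Young formula \cite{Ton}. The recent entropy formula for surfaces \cite{Zan2} leaves the $C^1$ case aside.

In this paper we make no domination assumption and determine when \eqref{main} holds.

\begin{maintheorem}
Let $d\ge4$ and let $\omega$ be a modulus of continuity. Inequality \eqref{main} holds for all $C^{1,\omega}$ diffeomorphisms of closed $d$-manifolds, all ergodic measures, and all $k$ up to the number of positive exponents, if and only if
$$\int_1^\infty\frac{|\log\omega(e^{-s})|}{s^2}\,ds=\infty .$$
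In dimension two it holds for every $C^1$ diffeomorphism.
\end{maintheorem}

This is the combination of Theorems \ref{A}, \ref{B} and \ref{C} below.

\subsection{Definitions}

Throughout, $f$ is a $C^1$ diffeomorphism of a closed Riemannian manifold $M$ of dimension $d$, and $\mu$ is an ergodic invariant probability measure. Let $\lambda_1>\dots>\lambda_u$ be the distinct positive exponents of $\mu$, with Oseledets bundles $E^1,\dots,E^u$. Put
$$d_i=\dim(E^1\oplus\dots\oplus E^i),\qquad \Delta_k=\sum_{k<j\le d_u}\chi_j .$$
If $f$ is $C^{1+\alpha}$, then $W^i(x)$ is the Pesin unstable manifold tangent to $E^1\oplus\dots\oplus E^i$, and $W^i_\rho(x)$ is the component of $x$ in $W^i(x)\cap B(x,\rho)$.

\begin{Definition}
A \emph{modulus} is a continuous, concave, nondecreasing, nonzero function $\omega:[0,\infty)\to[0,1]$ with $\omega(0)=0$. The map $f$ is $C^{1,\omega}$ if $\|Df_x-Df_y\|\le C\omega(|x-y|)$ in charts. We write
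$$\varphi(s)=-\log\omega(e^{-s}),\qquad I(\omega)=\int_1^\infty\varphi(s)s^{-2}\,ds .$$
\end{Definition}

\begin{Definition}
The \emph{volume growth} in dimension $k$, and the \emph{integrated volume growth} on an open set $U$, are
\begin{align*}
v_k(f)&=\sup_{\sigma\in C^\infty([0,1]^k,M)}\ \limsup_{n\to\infty}\frac1n\log^+\vol(f^n\circ\sigma),\\
\hat v_k(f,U)&=\limsup_{n\to\infty}\frac1n\log^+\int_U\|\wedge^kDf^n_x\|\,dx .
\end{align*}
Volumes are counted with multiplicity.
\end{Definition}

\subsection{Main results}

\begin{theoremalph}\label{A}
Let $f$ be $C^{1,\omega}$ with $I(\omega)=\infty$, and let $1\le k\le d_u$.
\begin{enumerate}
\item For every open set $U$ with $\mu(U)>0$,
$$h(f,\mu)\le\hat v_k(f,U)+\Delta_k\le v_k(f)+\Delta_k .$$
\item If $f$ is $C^{1+\alpha}$ and $k\le d_i$, then for $\mu$-a.e.\ $x$ and all small $\rho>0$,
$$h(f,\mu)\le\liminf_{n\to\infty}\frac1n\log\int_{W^i_\rho(x)}\big\|\wedge^kDf^n|_{TW^i}\big\|\,d\vol+\Delta_k .$$
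\end{enumerate}
\end{theoremalph}

The case $k=d_i$ of the second item is the known volume inequality of \cite{Zan,Bro}. The first item goes beyond H\"older regularity, and the next theorem shows that its hypothesis cannot be weakened.

\begin{theoremalph}\label{B}
Let $I(\omega)<\infty$ and $d\ge4$. There are a $C^{1,\omega}$ diffeomorphism $f$ of $M=\mathbb T^{d-2}\times S^2$ and an ergodic measure $\mu$ such that:
\begin{enumerate}
\item $h(f,\mu)>0$, and $\mu$ has at least two positive exponents, counted with multiplicity;
\item $v_k(f)=0$ for all $k\ge2$, and also for $k=1$ if $d\ge6$;
\item $\hat v_k(f,M)=0$ for all $k\ge1$.
\end{enumerate}
\end{theoremalph}

Thus \eqref{main} fails for $k=d_u$. Przytycki's inequality $h_{\rm top}\le\max_k\hat v_k$ fails when $d\ge4$, and Newhouse's inequality $h_{\rm top}\le\max_kv_k$ fails when $d\ge6$.

\begin{theoremalph}\label{C}
Every $C^1$ diffeomorphism of a closed surface satisfies
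$$h_{\rm top}(f)\le\hat v_1(f,M)\le v_1(f).$$
\end{theoremalph}

On a surface, a measure of positive entropy has $d_u=1$, by Ruelle's inequality for $f$ and $f^{-1}$. So Theorem \ref{C} gives \eqref{main}.

\subsection{Remarks}

The threshold lies strictly below the H\"older classes and well above the Dini condition. For $\omega(t)=t^{(\log\log(1/t))^{-\beta}}$ near $0$, the inequality holds exactly when $\beta\le1$. It fails for the Dini modulus $\exp(-|\log t|^{1/2})$.

We do not know what happens in dimension three when $I(\omega)<\infty$. For non-H\"older moduli, we do not know whether a lower limit can be used in Theorem \ref{A}(1).

The proof of Theorem \ref{A} follows Przytycki and Newhouse. The new point is that their argument can be run at suitably chosen times (Lemma \ref{times}). Theorem \ref{B} exploits the possibility, in low regularity, of turning an expanded direction into a contracted one at very small scales, as in \cite{Pug,Boc,BCS}. Its linear part is modelled on Schr\"odinger cocycles at the bottom of the spectrum (compare \cite{Bje}). Its volume estimates use polynomial approximation in the manner of Yomdin \cite{Yom}. The noninvertible $C^1$ counterexample to the entropy conjecture in \cite{OAI} concerns the opposite inequality: it has zero entropy and positive homological growth. The proof of Theorem \ref{C} is in the spirit of Gromov's comparison of entropy with volumes of graphs \cite{Gro}.

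\section{Basic properties}

We first state the known results that we use. The Oseledets--Pesin reduction theorem needs only $C^1$ regularity.

\begin{Lemma}[{\cite[Section S.2]{KM}}]\label{red}
For every $\eps>0$ there are measurable linear isomorphisms $C_x:\R^d\to T_xM$ and a measurable function $q\ge0$ such that, $\mu$-a.e.,
$$\|C_x\|\le1,\qquad\|C_x^{-1}\|\le e^{q(x)},\qquad|q(fx)-q(x)|\le\eps .$$
Moreover $A_x=C_{fx}^{-1}Df_xC_x$ is block diagonal. It has one block for each exponent $\lambda$, in decreasing order, with singular values in $[e^{\lambda-\eps},e^{\lambda+\eps}]$.
\end{Lemma}

\begin{Lemma}\label{sep}
Let $\eps>0$.
\begin{enumerate}
\item \emph{(\cite[Theorem 1.1]{Kat})} For $\eta>0$ there is $\tau>0$ such that, for all large $n$, every set of measure at least $\eta$ contains $e^{n(h(f,\mu)-\eps)}$ points that are $(n,\tau)$-separated.
\item \emph{(\cite[Theorem C$'$, Proposition 7.2.1]{LY}, \cite{Bro}, \cite[Section 3.2]{Zan})} Let $f$ be $C^{1+\alpha}$. Let $h_i$ be the entropy along $W^i$, and $\mu^i_x$ the conditional measures for a partition subordinate to $W^i$. Then $h(f,\mu)\le h_i+\Delta_{d_i}$. For a.e.\ $x$, each $W^i_\rho(x)$ has positive $\mu_x^i$-measure. Every set of positive $\mu^i_x$-measure contains, for some $\tau>0$ and all large $n$, at least $e^{n(h_i-\eps)}$ points that are $(n,\tau)$-separated.
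\end{enumerate}
\end{Lemma}

The divergence of $I(\omega)$ is used only in the next lemma.

\begin{Lemma}\label{times}
Let $I(\omega)=\infty$ and $\eps>0$. Let $q\ge0$ be measurable with $|q\circ f-q|\le1$, and put
$$G_n=\{x:\ q(f^jx)\le\tfrac12\varphi(\eps n)\text{ for }0\le j\le n\}.$$
Then $\limsup_n\mu(G_n)=1$.
\end{Lemma}

\begin{proof}
For integers $l\ge1$ the sets $\{q\le l<q\circ f\}$ are disjoint, so their measures $p_l$ are summable. Let $n_l$ be the least $n\ge1$ with $\varphi(\eps n)\ge2l$. An orbit leaving $\{q\le l\}$ must visit $\{q\le l<q\circ f\}$, so
$$1-\mu(G_{n_l})\le\mu\{q>l\}+n_lp_l .$$
On the other hand,
$$\sum_l\frac1{n_l}=\int_1^\infty\#\{l:n_l\le s\}\frac{ds}{s^2}=\int_1^\infty\big\lfloor\tfrac12\varphi(\eps\lfloor s\rfloor)\big\rfloor\frac{ds}{s^2}=\infty .$$
Hence $\liminf n_lp_l=0$.
\end{proof}

The following gluing argument is of the kind used by Kozlovski \cite{Koz}.

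\begin{Lemma}\label{glue}
$\hat v_k(f,M)\le v_k(f)$.
\end{Lemma}

\begin{proof}
Fix a finite atlas. In a chart, $\|\wedge^kDf^n\|$ is comparable to the sum of the Jacobians of $f^n$ along the coordinate $k$-planes. By Fubini's theorem, some chart contains a coordinate $k$-cube $K_n$ of side $1/n$ with
$$\vol(f^nK_n)\ge cn^{-k}\int_M\|\wedge^kDf^n\|.$$
Choose a subsequence $n_l$ realizing the upper limit, such that $K_{n_l}\subset B(a,2^{-l^2})$ for a fixed point $a$ of a fixed chart. Let $\sigma_l$ map the middle half of $[2^{-l},2^{1-l}]^k$ affinely onto $K_{n_l}$. Let $\beta_l$ be a rescaled bump function, supported in this cube and equal to $1$ on its middle half. The $C^r$ norm of $\beta_l(\sigma_l-a)$ is $O(2^{lr-l^2})$. So $\sigma=a+\sum_{l\ge l_0}\beta_l(\sigma_l-a)$ is $C^\infty$, and $\vol(f^{n_l}\sigma)\ge\vol(f^{n_l}K_{n_l})$.
\end{proof}

Finally, let $P$ be a rational map of $\R^k$ of degree at most $D$, and $E$ a Borel subset of its domain. The area formula and B\'ezout's theorem give
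\begin{equation}\label{bez}
\int_E|\det DP|\le D^k\operatorname{Leb}(P(E)).
\end{equation}

\section{Proof of Theorem \ref{A}}

Fix $\eps>0$, small compared with $\lambda_u$ and with the gaps between exponents. For $i\le u$ write $z=(a,a')\in\R^{d_i}\times\R^{d-d_i}$ and $\mathcal C_i=\{|a'|\le|a|\}$. An \emph{$i$-graph} is the graph of a $1$-Lipschitz $C^1$ map $\R^{d_i}\to\R^{d-d_i}$.

\subsection{Volume growth in one dynamical ball}

\begin{Lemma}\label{ball}
There is $\delta>0$ with the following property. Let $F_0,\dots,F_{n-1}$ be $C^1$ maps of $\R^d$ with $F_j(0)=0$ and $\|DF_j-A_j\|\le\delta$, where the $A_j$ are block diagonal as in Lemma \ref{red}. Put $F^j=F_{j-1}\circ\dots\circ F_0$. Let $r>0$ and $k\le d_i$. Let $\Gamma$ be an $i$-graph through $0$ or, when $i=u$, a plane $\{a'=\mathrm{const}\}$ with $|a'|\le re^{-2\eps n}$. Then $\Gamma'=\{z\in\Gamma:|F^jz|\le2r\text{ for }0\le j\le n\}$ satisfies
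$$\int_{\Gamma'}\big\|\wedge^kDF^n|_{T\Gamma}\big\|\ge c(d)\,r^{d_i}e^{-n(\Delta_k-\Delta_{d_i}+4d\eps)} .$$
\end{Lemma}

\begin{proof}
For small $\delta$ and every $i\le u$, both $F_j$ and $DF_j$ preserve $\mathcal C_i$, and there they multiply $|a|$ by at least $e^{\lambda_i-2\eps}>1$. The usual graph transform shows that $F_j$ maps $i$-graphs onto $i$-graphs. Outside $\mathcal C_u$, the map $F_j$ multiplies $|a'|$ by at most $e^{2\eps}$.

Let $z\in\Gamma$, write $F^jz=(a_j,a'_j)$, and suppose $|a_n|\le r$. If $F^jz\in\mathcal C_i$, then $|a'_j|\le|a_j|\le r$. Otherwise $\Gamma$ is a plane and the orbit has been outside $\mathcal C_u$ since time $0$, so $|a_j|\le|a_j'|\le e^{2\eps j}|a_0'|\le r$. Thus $z\in\Gamma'$, and $\vol(F^n\Gamma')\ge c\,r^{d_i}$. Since $\|\wedge^{d_i}DF_j\|\le e^{\chi_1+\dots+\chi_{d_i}+2d\eps}$, we get
$$\vol(\Gamma')\ge c\,r^{d_i}e^{-n(\chi_1+\dots+\chi_{d_i}+2d\eps)} .$$

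For each $l\le i$, a tangent plane of $\Gamma$ contains a $d_l$-dimensional subspace of $\mathcal C_l$. By the min-max principle, the $j$-th singular value of $DF^n|_{T\Gamma}$ is at least $e^{n(\chi_j-2\eps)}/\sqrt2$. Multiply these bounds for $j\le k$ and integrate over $\Gamma'$.
\end{proof}

\subsection{The inequality on open sets}

Put $\Psi_x=\exp_x\circ\,C_x$ and $r=e^{-\eps n}$. Let $x\in G_n$ and $j<n$. On the ball of radius $4r$,
$$\big\|D(\Psi_{f^{j+1}x}^{-1}\circ f\circ\Psi_{f^jx})-A_{f^jx}\big\|\le Ce^{\varphi(\eps n)/2}\omega(r)=Ce^{-\varphi(\eps n)/2}.$$
This tends to $0$. For large $n$ we can therefore cut off the nonlinear part outside the ball of radius $2r$, and obtain maps $F_j$ as in Lemma \ref{ball}. By concavity $\varphi(s)\le s+C$, so these charts distort lengths by at most $e^{\eps n}$.

Apply Lemma \ref{ball} with $i=u$ and integrate over the planes. The set $B_x=\{y:d(f^jx,f^jy)\le2r,\ 0\le j\le n\}$ then satisfies
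$$\int_{B_x}\|\wedge^kDf^n\|\ge e^{-n(\Delta_k+C_d\eps)},$$
where $C_d$ depends only on $d$.

Take a compact set $K\subset U$ of positive measure. By Lemmas \ref{times} and \ref{sep}, for infinitely many $n$ the set $K\cap G_n$ contains $e^{n(h(f,\mu)-\eps)}$ points that are $(n,\tau)$-separated. For large $n$ their sets $B_x$ are disjoint and lie in $U$. Summing and letting $\eps\to0$ gives the first inequality of (1). The second is Lemma \ref{glue}.

\subsection{The inequality on unstable manifolds}

Now let $\varphi(s)=\alpha s$, and apply Lemma \ref{red} with $\alpha\eps/4$ in place of $\eps$. Then each set $\{q\le m\}$ lies in $G_n$ for all large $n$.

For a.e.\ $y$, the local manifold $W^i(y)$, read in the chart $\Psi_y$, agrees near $0$ with an $i$-graph. Let $Z_m$ be the set where $q\le m$ and this agreement holds on the ball of radius $1/m$. For a.e.\ $x$ and every small $\rho$, some set $Z_m\cap W^i_{\rho/2}(x)$ has positive $\mu^i_x$-measure. For all large $n$ it contains $e^{n(h_i-\eps)}$ points $y$ that are $(n,\tau)$-separated.

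The corresponding sets $\Psi_y(\Gamma')$ are disjoint subsets of $W^i_\rho(x)$. By Lemma \ref{ball}, each contributes at least $e^{-n(\Delta_k-\Delta_{d_i}+C_d\eps)}$ to the integral in (2). The lower limit in (2) is therefore at least $h_i+\Delta_{d_i}-\Delta_k\ge h(f,\mu)-\Delta_k$. \qed

\section{Proof of Theorem \ref{B}}

The example consists of a horseshoe, with coordinate $y$, which drives a recurrence $x_{t+1}+\kappa x_{t-1}=V(y_t,x_t)$. The horseshoe is switched off when $x$ becomes large. We arrange that an orbit can avoid this only by following a certain subshift extremely closely. The subshift has positive entropy, but the orbits that follow it form a set too thin to carry volume.

Let $L\ge3^{16}$ be large, and put
\begin{gather*}
\theta=L^{-6},\quad\gamma=\theta^{400},\quad\Lambda=\theta^{-402},\quad\nu=\Lambda^{-3},\quad\kappa=\Lambda\nu,\\
b=\Lambda+\nu,\quad B=3\Lambda,\quad\rho_m=\Lambda^{-100\cdot2^m}\quad(m\ge0).
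\end{gather*}
Let $S=100\log\Lambda$. Since $\varphi$ is nondecreasing,
$$\sum_m2^{-m}\varphi(2^mS)\le2S\int_S^\infty\varphi(s)s^{-2}\,ds .$$
As $I(\omega)<\infty$, we can fix $L$ so that the right side is less than $\log L$. The integers $w_m=m+\lfloor\varphi(2^mS)/\log L\rfloor$ are then strictly increasing, and
\begin{equation}\label{wm}
w_0=0,\qquad\sum_m2^{-m}w_m\le3,\qquad\omega(\rho_m)\ge L^{-w_m-1}.
\end{equation}
Below, $C$ denotes constants that may depend on the construction, but not on the orbit or its length. All auxiliary functions are chosen $C^2$ and piecewise polynomial, with finitely many pieces. Cutoff functions take values in $[0,1]$.

\subsection{The subshift}

Define words by $P_m=0^{w_m+1}\,1\,0^{w_m+1}$, $T_0=\emptyset$ and $T_{m+1}=T_mP_mT_m$. Let $T$ be the limiting one-sided sequence. The word $T_m$ contains $2^m-1$ ones, and $|T_m|\le6\cdot2^m$ by \eqref{wm}.

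A \emph{gap} is a maximal string of zeros in $T$. Fix a large $z_*$. Call an occurrence of $1$ \emph{free} if its distance to every gap of length $z\ge z_*$ exceeds $10z$. A finite word is \emph{legal} if it occurs in a sequence obtained from $T$ by changing some free $1$'s into $2$'s. Let $\Sigma$ be the set of two-sided sequences whose finite subwords are all legal. A word of \emph{radius} $r$ is a word $\ba=a_{-r}\dots a_r$.

\begin{Lemma}\label{words}
For $z_*$ large enough:
\begin{enumerate}
\item A legal word of radius at least $10\cdot2^m$ with $a_0\ne0$ contains, within distance $6\cdot2^m$ of its center, a nonzero letter with $w_m+1$ zeros on each side.
\item There are $O(N^2)$ legal words of length $N$ without the letter $2$.
\item A legal word of radius $\ell\ge5z_*$ containing a $2$ has no string of $\ell/5$ or more zeros.
\item $\Sigma$ carries an ergodic measure of positive entropy.
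\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The sequence $T$ consists of copies of $T_{m+1}$ separated by blocks $P_j$ with $j>m$. In the first case take the center of the copy containing $a_0$. In the second take $a_0$ itself. The required zeros lie in the word because $w_m\le3\cdot2^m$.

(2) Choose $m$ with $N\le|T_m|=O(N)$. Such a word lies in some $T_mP_jT_m$, and all $j$ with $w_j\ge N$ give the same subwords of length $N$.

(3) This follows from the definition of a free letter.

(4) The two gaps next to a block $P_j$, $j\ge1$, have length $z_j=w_j+2=o(2^j)$. The $i$-th block of $T$ is $P_j$ only if $2^j$ divides $i$. So, for large $j$, at most $4N2^{-j}$ of these gaps come within $10z_j$ of the first $N$ positions. At most $84N\sum_{z_j\ge z_*}2^{-j}z_j$ of these positions are therefore excluded. For large $z_*$, a fixed positive proportion of the positions of $T_m$ are free. The modified sequences thus generate a one-sided subshift of positive entropy. Take the natural extension of an ergodic measure of positive entropy on it.
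\end{proof}

\subsection{The diffeomorphism}

\paragraph{The horseshoe.}
Write $y=(y^+,y^-)\in\R^{e^+}\times\R^{e^-}$, with $e^+=\lceil d/2\rceil-1$ and $e^-=\lfloor d/2\rfloor-1$. On either factor let $A=\operatorname{diag}(L,L^2,\dots,L^2)$, and let $p_a=\frac{a-1}2(1,\dots,1)$ for $a=0,1,2$. Put
$$R_a=\big(p_a+A^{-1}[-1,1]^{e^+}\big)\times[-1,1]^{e^-},\qquad R=R_0\cup R_1\cup R_2,$$
$$H(y)=\big(A(y^+-p_a),\ p_a+A^{-1}y^-\big)\quad\text{on }R_a .$$

The boxes $R_a$ can be moved to the boxes $H(R_a)$ through disjoint boxes: shrink them, translate them, and inflate them. Divide this motion into small steps, and cut off each step outside the boxes. This extends $H$ to a diffeomorphism $(\mathrm{id}+X_p)\circ\dots\circ(\mathrm{id}+X_1)$, where the $X_i$ are compactly supported, piecewise polynomial, and satisfy $\|DX_i\|<1$. Replacing every $X_i$ by $cX_i$ gives an isotopy $H_c$ from $H_0=\mathrm{id}$ to $H_1=H$. We regard it as an isotopy of a large torus $\mathbb T^{d-2}$.

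The \emph{letter} of $y\in R_a$ is $a$. For a word $\ba$ of radius $r$, the set
$$Q_\ba=\{y:H^jy\in R_{a_j}\text{ for }|j|\le r\}$$
is a box with sides between $L^{-2r-2}$ and $2L^{-r}$. The boxes of radius $r+1$ inside it lie in the concentric box $\frac23Q_\ba$. Let $\beta_\ba$ be an affine rescaling of a fixed product of one-variable cutoffs, supported in $Q_\ba$ and equal to $1$ on $\frac23Q_\ba$. Its $C^2$ norm is $O(L^{4r})$.

\paragraph{The function $V$.}
Let $U_0$ be convex, equal to $bx$ for $x\ge-1$, and constant for $x\le-2$. Let $\psi$ satisfy
$$\psi(x)=x\ \ (x\ge-\tfrac12),\qquad\psi(x)=1\ \ (x\le-1),\qquad x\le\psi(x)\le1\ \ (-1\le x\le0).$$
Let $\ba$ be a legal word of radius $r$. If $a_0=0$, put $U_\ba=U_0$. Otherwise let $w=w(\ba)\le r$ be the largest integer such that $a_j=0$ for $0<|j|\le w$, and put
$$U_\ba(x)=2\nu x+\tfrac\Lambda2\theta^w\rho\,\psi(x/\rho)+\theta^r,\qquad\text{where }\rho=\rho_m\text{ if }w_m\le w<w_{m+1}.$$
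Let $\ba'$ be $\ba$ with its two end letters removed, and put $U_{\ba'}=B$ when $r=0$. Let $c_1$ be a cutoff equal to $1$ on $[-2B,1]$ and supported in $[-3B,2]$. Define
\begin{equation}\label{V}
V(y,x)=B+c_1(x)\sum_{\ba\text{ legal}}\beta_\ba(y)\big(U_\ba(x)-U_{\ba'}(x)\big).
\end{equation}

We check that $V$ is $C^{1,\omega}$. The derivative of $\rho\psi(x/\rho)$ is bounded and $C/\rho$-Lipschitz. By concavity, its $\omega$-seminorm is at most $C/\omega(\rho)$, which is at most $CL^w$ by \eqref{wm}. For $r\ge1$, the $\psi$-terms of $U_\ba$ and $U_{\ba'}$ cancel unless $w(\ba)=r$. So a term of radius $r$ in \eqref{V} has $C^1$ norm $O(L^{2r}\theta^r)=O(L^{-4r})$ and $C^{1,\omega}$ norm $O(L^{5r}\theta^r)=O(L^{-r})$. Terms of the same radius have disjoint supports, so the series converges in $C^{1,\omega}$.

For $y\in R$, let $\ba(y)$ be the longest legal word whose box contains $y$, and let $\ell(y)\le\infty$ be its radius. Put $w(y)=w(\ba(y))$ if the letter of $y$ is nonzero. The function $\ell$ changes by at most $1$ per step along an $H$-orbit in $R$.

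The sum \eqref{V} telescopes. So $V(y,x)$ is a convex combination of $U_{\ba(y)}(x)$, $U_{\ba(y)'}(x)$ and $B$, with the limit taken if $\ell(y)=\infty$. On $[-3B,2]$ we have $|U_\ba|\le B$. Hence $|V|\le B$. Also $V=B$ if $y\notin R$ or $x\ge2$.

For $y\in R$ and $-2B\le x\le2$ we obtain the following bounds, in which $w=w(y)$ and $\ell=\ell(y)$. First,
\begin{equation}\label{V1}
V\ge bx\qquad\text{if the letter of $y$ is $0$, or if }x\le0 .
\end{equation}
If the letter is nonzero, then
\begin{align}
V-2\nu x&\ge\tfrac\Lambda2\theta^wx&&\text{if }x\ge0,\label{V2}\\
V-2\nu x&\ge\theta^\ell-\Lambda\rho_m&&\text{if }w>w_m\text{ or }m=0,\label{V3}\\
V-2\nu x&\ge c(w)>0&&\text{if }w_m<w<\infty\text{ and }x\le-\rho_m .\label{V4}
\end{align}

\paragraph{The map $f$.}
Let $c_2$ be a compactly supported cutoff, equal to $1$ on $[-2B,2B]$, with $|c_2'|\le\kappa/(4B)$. For $v=(x,x')\in\R^2$ put
$$g_y(x,x')=\big(B+c_2(x')(V(y,x)-B)-\kappa x',\ x\big).$$
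The first component has $x'$-derivative at most $-\kappa/2$, so $g_y$ is a diffeomorphism.

Let $x_*=B/(1+\kappa)$ and $\zeta=(x-x_*)+i\sqrt\kappa\,(x'-x_*)$. Then $g_y$ differs by at most $2B$ from $\zeta\mapsto i\sqrt\kappa\,\zeta$. It equals this map on $\{|\zeta|\le1\}$ and outside a compact set. So it extends to the Riemann sphere $S^2$.

Fix a disk $N=\{|\zeta|\le r_0\}$ that contains this compact set and $[-2B,2B]^2$, and is mapped into itself by every $g_y$. Let $c_3$ be a cutoff depending on $|\zeta|^2$, equal to $1$ for $1\le|\zeta|\le r_0$, and vanishing near $0$ and $\infty$. Define
$$f(y,v)=\big(H_{c_3(g_yv)}(y),\ g_yv\big).$$
This is a $C^{1,\omega}$ diffeomorphism of $\mathbb T^{d-2}\times S^2$.

An orbit segment is \emph{active} if it lies in $\mathcal A=R\times[-2B,2]\times[-2B,2B]$. We write its points as $(y_t,x_t,x_{t-1})$. Along it,
$$y_{t+1}=Hy_t,\qquad x_{t+1}+\kappa x_{t-1}=V(y_t,x_t).$$
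Since $2B\kappa\le1$, the square $[-2B,2B]^2$ is forward invariant. An orbit with $\zeta\ne\infty$ has the following history.
\begin{itemize}
\item[(i)] Before $v$ enters $N$, the function $V$ plays no role. All but boundedly many of these steps are $(y,\zeta)\mapsto(y,i\sqrt\kappa\,\zeta)$.
\item[(ii)] A fixed number $C_0$ of steps after entering $N$, the point $v$ is in $[-2B,2B]^2$. If the orbit is then in $\mathcal A$, an active segment begins, and $y$ has evolved by $H$ during these $C_0$ steps.
\item[(iii)] At the first time from then on that the orbit is outside $\mathcal A$, we have $V=B$. Hence $x\ge B-1$ at all later times. After boundedly many steps $c_3=0$ for good, and the derivatives of all further iterates are uniformly bounded.
\end{itemize}

\subsection{Active segments}

For a real sequence $(x_j)$ put $\xi_j=x_{j+1}-\nu x_j$ and $\eta_j=\kappa x_{j-1}-\nu x_j$. Then $\xi_j+\eta_j=x_{j+1}+\kappa x_{j-1}-2\nu x_j$. Using $\kappa=\Lambda\nu$, one checks that
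\begin{equation}\label{xi}
x_{j+1}+\kappa x_{j-1}\ge bx_j-e_j\ \Longrightarrow\ \xi_{j-1}\le\Lambda^{-1}(\xi_j+e_j),\quad\eta_{j+1}\le\nu(\eta_j+e_j).
\end{equation}

\begin{Lemma}\label{max}
Let $x_0>0$ and $0\le w<\infty$. Suppose that $\xi_0+\eta_0\ge\frac\Lambda2\theta^wx_0$, and that $x_{j+1}+\kappa x_{j-1}\ge bx_j$ for $0<|j|\le w$. Then $x_j>\gamma^{-|j|}x_0$ for some $|j|\le w+1$.
\end{Lemma}

\begin{proof}
Suppose not, and normalize $x_0=1$. If $\xi_0>0$, then by \eqref{xi} and induction $\xi_j$ and $x_j$ are positive for $0\le j\le w$. So
$$\xi_0\le\Lambda^{-w}\xi_w\le\Lambda^{-w}x_{w+1}\le\Lambda^{-w}\gamma^{-w-1}=\Lambda\theta^{2w+2}.$$
The same argument backwards gives $\eta_0\le\Lambda\theta^{2w+2}$. This contradicts the first hypothesis.
\end{proof}

By \eqref{V1} and \eqref{V2}, the lemma applies at times of an active segment with $x_j>0$, provided its range lies in the segment. We take $w=0$ if the letter is $0$, and $w=w(y_j)$ otherwise.

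\begin{proof}[Proof of Theorem \ref{B}(1)]
Let $K$ be the set of points with $H$-itinerary in $\Sigma$. Then $V(y,0)=0$ on $K$. So $K\times\{(0,0)\}$ is $f$-invariant, and $f$ is conjugate on it to the shift on $\Sigma$. Let $\mu$ be given by Lemma \ref{words}(4). The derivative of $f$ is block triangular, and $y^+$ contributes $e^+\ge1$ positive exponents.

Almost every itinerary has infinitely many nonzero letters, so all the numbers $w(y_j)$ are finite. Solve the linearized recurrence
$$X_{j+1}+\kappa X_{j-1}=\partial_xV(y_j,0)X_j\quad(j\ge0),$$
with $X_0=1$ and $X_j=0$ for $j<0$. Lemma \ref{max} applies wherever $X_j>0$. It shows that $X_j\gamma^j$ has no maximum, so this sequence does not tend to $0$. This gives a further positive exponent.
\end{proof}

In the next three lemmas we consider an active segment with times $0,\dots,n$. We write $\ell_t=\ell(y_t)$ and $D_t=\min(t,n-t)$.

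\begin{Lemma}\label{small}
If the letter at time $t$ is nonzero, then $V(y_t,x_t)-2\nu x_t\le C\gamma^{D_t/2}$. If moreover $w(y_t)<D_t/2$, then $x_j\le C\gamma^{D_t/2-|j-t|}$ for $|j-t|\le D_t$.
\end{Lemma}

\begin{proof}
Put $D=D_t$. We must bound $\xi_t+\eta_t$. All the $\xi_j$ and $\eta_j$ are bounded. If $w(y_t)\ge D/2$, apply \eqref{xi} with $e_j=0$ along the zeros on both sides of $t$.

Let $w(y_t)<D/2$. Maximize $x_j\gamma^{|j-t|}$ over $|j-t|\le D$. A nonzero letter at $j\ne t$ has $w(y_j)<|j-t|$. So by Lemma \ref{max}, a positive maximum cannot be attained at a time with $|j-t|\le D/2-1$. As $x_j\le2$, this proves the second assertion.

By \eqref{V1} and \eqref{V2}, the hypothesis of \eqref{xi} always holds with $e_j=b\max(x_j,0)$. Since $\Lambda\gamma>2$, iteration gives
$$\xi_t\le C\Lambda^{-D}+C\sum_{i\ge1}\Lambda^{-i}\gamma^{D/2-i}\le C\gamma^{D/2}.$$
The bound for $\eta_t$ is obtained in the same way.
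\end{proof}

\begin{Lemma}\label{legal}
If the letter at time $t$ is nonzero, then $\ell_t\ge50D_t-C$.
\end{Lemma}

\begin{proof}
Assume $\ell=\ell_t<\infty$, and let $m\ge0$ be least with $\ell<2000\cdot2^m$. If $m=0$, put $t'=t$. Otherwise Lemma \ref{words}(1) gives a nonzero letter at a time $t'$ with $|t'-t|\le\ell/100$ and $w(H^{t'}y_0)>w_m$.

If $|t'-t|\ge D_t/2$, then $\ell\ge50D_t$. Otherwise $D_{t'}\ge D_t/2$ and $\ell_{t'}\le2\ell$. Then \eqref{V3} and Lemma \ref{small} give
$$\theta^{2\ell}\le\Lambda\rho_m+C\gamma^{D_t/4}.$$
By the choice of $m$ we have $\Lambda\rho_m\le\frac12\theta^{2\ell}$. Hence $\theta^{2\ell}\le C\theta^{100D_t}$.
\end{proof}

Call the times $0$ and $n$ \emph{exceptional}. Call a time $0<t<n$ exceptional in the following two cases.
\begin{itemize}
\item The letter is nonzero and $x_t\notin[-\rho/2,1]$. Here $\rho$ is the parameter attached to $w(y_t)$, with $\rho=0$ if $w(y_t)=\infty$.
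\item The letter is $0$, and $t$ is the first time of its string of zeros in $(0,n)$ with $|x_t|>1$.
\end{itemize}
In the second case, if $x_t>1$ then $x_{t+1}>2$, which is impossible in an active segment. If $x_t<-1$, then $x_j\le-2$ for the rest of the string, and there $V$ is constant. So at every non-exceptional time $V$ is given by a formula affine in $x$.

\begin{Lemma}\label{exc}
For every $\eps>0$, the number of exceptional times is at most $\eps n+C_\eps$.
\end{Lemma}

\begin{proof}
Fix $m_0\ge1$ and put $m=m_0+1$. Consider a nonzero letter at a time $t$ with $w(y_t)<w_{m_0}$. We claim that if $D_t$ is large enough, then $|x_j|<\rho_{m_0}/2$ for $|j-t|\le w_{m_0}$. Below, $o(1)$ refers to $D_t\to\infty$.

By Lemmas \ref{legal} and \ref{words}(1), there is a nonzero letter at a time $t'$ with $|t'-t|\le6\cdot2^m$ and $w(y_{t'})>w_m$. Then $t'\ne t$, so $w(y_{t'})\le6\cdot2^m$. By \eqref{V4} and Lemma \ref{small}, $x_{t'}>-\rho_m$.

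Lemma \ref{small} also gives $x_j\le o(1)$ at bounded distance from $t$. Write $x^-=\max(-x,0)$. Since $x_{j+1}+\kappa x_{j-1}\ge-bx_j^-$ and $b/\kappa\le\Lambda^4$, we get $x^-_{j\pm1}\le\Lambda^4x_j^-+o(1)$. For $|j-t|\le w_{m_0}$ we have $|j-t'|\le8\cdot2^m$. Hence
$$x_j^-\le\Lambda^{32\cdot2^m}\rho_m+o(1)=\Lambda^{-136\cdot2^{m_0}}+o(1),$$
which proves the claim.

So, away from the ends of the segment, an exceptional time is of one of two kinds. It is a nonzero letter with $w\ge w_{m_0}$, or it is the only exceptional time in a string of at least $w_{m_0}$ zeros. There are at most $2n/w_{m_0}+C$ of these, and $m_0$ is arbitrary.
\end{proof}

\subsection{Counting itineraries}

Fix a large $n$. Let $\delta$ be the largest of the numbers $\rho_m$ with $\delta\le e^{-C_1n}$, where the large constant $C_1$ is chosen in the next subsection. Define the integer $J$ by $\delta=L^{-4J}$. Then $2n<J=O(n)$.

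Consider an active segment with times $0,\dots,n'$, where $n'\le n$. For $-C_0\le t\le n'$, let $\ba_t$ be the word $\ba(H^ty_0)$, cut down to radius $J$ if it is longer. It is empty if $H^ty_0\notin R$. The sequence $(\ba_t)$ is the \emph{type} of the segment.

\begin{Lemma}\label{types}
One can attach a number $s\in[L^{-J/2},1]$ to each type, so that the following holds.
\begin{enumerate}
\item For segments of a given type, $y_0$ and $y_{n'}$ each lie in a fixed box with sides at most $Cs$.
\item The sum of $s$ over all types is at most $n^C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $t_1$ be the last time $\le n'/2$ with a nonzero letter, and $t_2$ the first such time $>n'/2$. Omit them if they do not exist. By Lemma \ref{legal}, the words $\ba_{t_1}$ and $\ba_{t_2}$ give all but boundedly many letters in $[0,t_1]$ and $[t_2,n']$. The letters in between are zeros.

Let $r_t$ be the radius of $\ba_t$. The endpoints $t\pm r_t$ are nondecreasing on $[0,n']$. So the type is determined by the itinerary of $y_0$ on $[-r_0-2C_0-1,\,n'+r_{n'}+1]$. Up to boundedly many choices, it is therefore determined by $t_1$, $t_2$ and the four words $\ba_0,\ba_{t_1},\ba_{t_2},\ba_{n'}$.

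Let $\ell$ be the largest radius among those of the four words that contain a $2$, with $\ell=0$ if there is none. Put $s=L^{-\ell/2}$. By Lemma \ref{words}(2), at most $n^C3^{8\ell}$ types have a given $\ell$. Since $L\ge3^{16}$, this proves (2).

For (1) we may assume that $\ell$ is large. Let $\ba_t$ be the word realizing $\ell$. Suppose $n'-t\ge\ell/2$. Then $\ell\le2n<J$, so $\ell=\ell_t$. By Lemma \ref{words}(3), there is a nonzero letter at some $t'\in[t+\ell/8,\,t+3\ell/8]$. Lemma \ref{legal} gives $\ell_{t'}\ge6\ell-C$, whereas $\ell_{t'}\le2\ell$. This is a contradiction. So $n'-t<\ell/2$, and in the same way $t<\ell/2$. The word $\ba_t$ thus prescribes the itineraries of $y_0$ and $y_{n'}$ to radius $\lfloor\ell/2\rfloor$.
\end{proof}

\begin{Lemma}\label{curve}
Let $d\ge6$. The active segments for which $y_0$ is within $\delta^2$ of a given rational curve of degree at most $D$ have at most $C_Dn^C$ types.
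\end{Lemma}

\begin{proof}
Up to boundedly many choices, the type is determined by two words of length at most $2J$. They are the forward and backward itineraries of $y_0$, stopped on leaving $R$. It suffices to count the forward words of each length $j\le2J$. The backward words are treated in the same way, using $y^-$.

Project to the first two coordinates of $y^+$. Suppose two words of length $j$ first differ at index $i$. For corresponding points, these two coordinates differ by $L^{-i}(c+O(1/L))$ and $L^{-2i}(c+O(1/L))$, with the same $c\in\{\pm\frac12,\pm1\}$. The chord between the nearby points of the curve therefore has slope in $[L^{-i}/2,\,2L^{-i}]$.

Cut the curve into $O_D(j)$ arcs on which both coordinates are monotone and the absolute slope crosses none of the values $L^{-i-1/2}$, $0\le i\le j$. The words met by one such arc can first differ at only one index. So there are at most three of them.
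\end{proof}

\subsection{Volume growth}

Let $\sigma:[0,1]^k\to M$ be $C^\infty$ and let $\eps>0$. Divide $[0,1]^k$ into $O(e^{\eps kn})$ cubes of side about $e^{-\eps n}$. Use the coordinate $1/\zeta$ near $\zeta=\infty$. On each cube, $\sigma$ is within $\delta^3$, in the $C^1$ norm, of a Taylor polynomial $\tilde\sigma$ whose degree does not depend on $n$. We show that each cube contributes $e^{o(n)}$ to $\vol(f^n\sigma)$, uniformly in the cube. As $\eps$ is arbitrary, this gives zero growth.

\paragraph{Polynomial models.}
A \emph{model} of $f$ at a point $z$ is a polynomial map $P$ obtained as follows. Discard the terms of radius greater than $J$ in \eqref{V}. Replace each piecewise polynomial function by a piece valid at the point where it is evaluated. On $R_a$, use the affine formula for $H$. We make one exception: if $\rho\le\delta$ and $-\rho<x<-\rho/2$, replace $\rho\psi(x/\rho)$ by either of the functions $\pm\|\psi'\|_\infty x$.

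Then $|P(z)-f(z)|=O(\delta)$. The remaining nonlinear $\psi$-terms have $\rho\ge\delta^{1/2}$, since $\rho_{m+1}=\rho_m^2$. Also $L^{-2J}=\delta^{1/2}$. So $\|DP\|=O(1)$ and $\|D^2P\|=O(\delta^{-1/2})$ on the ball of radius $\delta^{1/2}$ about $z$.

Up to an error $O(\delta)$, we recover $Df(z)$ from $DP(z)$ by restoring the true slopes $\psi'(x/\rho)$ in place of $\pm\|\psi'\|_\infty$. Changing one such slope changes the derivative by a matrix of rank one. A minor of a product of derivatives is therefore affine in each slope, and its absolute value is largest at one of the two extreme slopes.

Now compose models along the orbit of $\sigma(p)$ for $t\le n$ steps, including the rational change of chart from $1/\zeta$ to $\zeta$. Call the result a \emph{formula} $\Phi$ for $p$. The accumulated errors are at most $C^n\delta$ in position and $C^n\delta^{1/2}$ in the minors, where $C$ does not depend on $C_1$. Fix $C_1$ large enough. Then $|f^t\sigma(p)-\Phi\tilde\sigma(p)|\le\delta^{1/2}$, and for every coordinate projection $\pi$ to $\R^k$,
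\begin{equation}\label{model}
|\det D(\pi f^t\sigma)(p)|\le1+\max_{\Phi\text{ for }p}|\det D(\pi\Phi\tilde\sigma)(p)| .
\end{equation}

\paragraph{Reduction to active segments.}
Up to and including the time $\tau$ of entry into $N$, there are only $n^C$ formulas, and they have bounded degree. By \eqref{model} and \eqref{bez}, the volume of this part of each iterate is at most $n^C$. Steps (ii) and (iii) multiply volumes by a bounded factor.

So it suffices to fix $\tau$ and $t\le n$, and to bound the volume of $f^t\sigma$ on the set $E_t$ of parameters that enter $N$ at time $\tau$ and are active from time $\tau+C_0$ to time $t$.

We claim that \emph{each type gives only $e^{o(n)}$ formulas, each of degree $e^{o(n)}$}. The steps before the active segment give boundedly many choices. On the active segment, each $y_j$ is a fixed diagonal affine function of the starting point $y_0$. So the pieces of all the $\beta_{\ba_j}$ are determined by the cell containing $y_0$ in a grid with $O(n)$ breakpoints per coordinate. By Lemma \ref{exc}, there are $e^{o(n)}$ ways to choose the exceptional times and the pieces used at them. These choices determine the pieces at all other times. A non-exceptional step is affine in $(x,x')$ and adds at most $C$ to the degree. An exceptional step multiplies the degree by at most $C$. This proves the claim.

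\paragraph{Disks of dimension $k\ge2$.}
Suppose that $\pi$ retains a coordinate of $y$. Let $\Phi$ be a formula whose type has weight $s$. By Lemma \ref{types}(1), the parameters for which $\Phi$ is a formula are sent by $\pi\Phi\tilde\sigma$ into a set of measure at most $C(s+\delta^{1/2})\le2Cs$. So \eqref{model}, \eqref{bez} and Lemma \ref{types}(2) give
\begin{equation}\label{vol}
\int_{E_t}|\det D(\pi f^t\sigma)|\le1+e^{o(n)}\sum_{\rm types}s=e^{o(n)}.
\end{equation}
The only other projection is the one to $(x,x')$, when $k=2$. Here we use
$$dx_{t+1}\wedge dx_t=\kappa\,dx_t\wedge dx_{t-1}+\sum_i\partial_{y^i}V\,dy^i_t\wedge dx_t .$$
Together with \eqref{vol} and $E_{t+1}\subset E_t$, this shows that $a_t=\int_{E_t}|dx_t\wedge dx_{t-1}|$ satisfies $a_{t+1}\le\kappa a_t+e^{o(n)}$. The initial value is at most $n^C$, so $a_t\le e^{o(n)}$. Hence $v_k(f)=0$.

\paragraph{Curves when $d\ge6$.}
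By (i) and (ii), the $y$-coordinate at the start of the active segment does not depend on $V$. So it is within $\delta^2$ of one of boundedly many rational curves of bounded degree. By Lemma \ref{curve}, only $n^C$ types occur. Now \eqref{model} and \eqref{bez} bound the length by $e^{o(n)}$. This completes the proof of Theorem \ref{B}(2).

\paragraph{Integrated growth.}
For $k\ge2$, use Lemma \ref{glue}. Let $k=1$. During phase (i) we have $\|Df^t\|\le C|\det Df^t|$. Changing variables at the start of the active segment, we get
$$\int_M\|Df^n\|\le Cn+Cn\sum_{t\le n}\int_{\mathcal A_t}\|Df^t\|,$$
where $\mathcal A_t$ is the set of starting points of active segments of length $t$.

The entry $\partial(f^t)^j/\partial z^i$ is the Jacobian of the map that replaces the $i$-th coordinate of $z$ by $(f^t)^j(z)$ and keeps the others. Since $d-2\ge2$, this map keeps at least one coordinate of $y_0$. By Lemma \ref{types}(1), that coordinate ranges over an interval of length $Cs$ for each type. The proof of \eqref{vol} applies and bounds the integral of the absolute value of the entry by $e^{o(n)}$. This proves Theorem \ref{B}(3). \qed

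\section{Proof of Theorem \ref{C}}

Fix a small $\tau>0$, and cover $M$ by open disks $B(c_a,\tau)$, $1\le a\le N$. Let $\varrho_a=d(\cdot,c_a)$ and $I_m=\int_M\|Df^m\|$. For $0\le j<n$ and each $a$, choose $r_{j,a}\in[\tau,2\tau]$ uniformly and independently. Consider the $C^1$ simple closed curves
$$\Gamma_{j,a}=f^{-j}\{\varrho_a=r_{j,a}\}.$$

Take distinct pairs $(i,a)$ and $(j,b)$ with $i\le j$. On the set where both components lie in $[\tau,2\tau]$, the map $(\varrho_a,\varrho_b\circ f^{j-i})$ has Jacobian at most $\|Df^{j-i}\|$. By the area formula, the expected number of points of $\Gamma_{i,a}\cap\Gamma_{j,b}$ is at most $\tau^{-2}I_{j-i}$. So we can fix the radii so that the total number of pairwise intersections is at most $N^2\tau^{-2}n\sum_{m<n}I_m$.

Remove the curves from $M$ one at a time. A curve that meets the previous ones in $p$ points is cut by them into at most $\max(p,1)$ connected pieces. Removing one piece splits a component of the complement into at most two. The final complement therefore has at most
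$$1+Nn+N^2\tau^{-2}n\sum_{m<n}I_m$$
components.

For each $j<n$, the image of a component under $f^j$ meets some $B(c_a,\tau)$ and avoids the circle $\{\varrho_a=r_{j,a}\}$. So it lies in $B(c_a,2\tau)$. The closures of the components cover $M$, and each contains at most one point of an $(n,5\tau)$-separated set. Letting $n\to\infty$ and then $\tau\to0$ gives $h_{\rm top}(f)\le\hat v_1(f,M)$. Lemma \ref{glue} completes the proof. \qed

\end{document}
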